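\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\mtwo}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
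\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{\textbf{Singularity degrees of the matrix Dyson equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the singularities of the limiting density of states of Kronecker random matrices and of self-adjoint polynomials in Wigner matrices. No assumption is made on the mean, the covariance or the energy. At distance $\tau$ from any non-isolated point of its support the density is of order $\tau^{-\ell/(\ell+2)}$ on at least one side, and no larger on the other. Here $\ell\ge-\frac23$ is an integer multiple of $\frac16$, and every such value occurs. We compute $\ell$ from a longest path in a weighted graph attached to the model. For centered models without an atom at the origin, $\ell+1$ is the Loewy length of the underlying linear pencil.
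\end{abstract}

\section{Introduction}

The spectrum of a large Hermitian random matrix is typically governed by a self-consistent equation. For a Wigner matrix this is the scalar equation of the semicircle law. For a \emph{Kronecker matrix} $H_0\otimes1+\sum_{\alpha=1}^dH_\alpha\otimes W_\alpha$, built from fixed Hermitian $K\times K$ matrices $H_\alpha$ and independent Wigner matrices $W_\alpha$, it is the \emph{matrix Dyson equation}
\begin{equation}\label{MDE}
-M^{-1}=z-H_0+\cS M,\qquad \cS Z:=\sum_{\alpha=1}^dH_\alpha ZH_\alpha,\qquad \im z>0,\quad \im M>0,
\end{equation}
see \cite{HRS,AEKN}. The \emph{self-consistent density of states} $\rho$ is the measure with Stieltjes transform $\frac1K\tr M$. Equivalently, it is the distribution of $H_0+\sum_\alpha H_\alpha s_\alpha$, where $s_1,\dots,s_d$ are free standard semicircular elements. Block matrices with a variance profile lead to such an equation, and so do polynomials in Wigner matrices after linearization.

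If $\cS$ is flat, meaning that $\cS Z$ is comparable to $\tr Z$ for $Z\ge0$, and $M$ is bounded, then the only singularities of $\rho$ are square root edges and cubic root cusps \cite{AEK17,AltEK}. Flatness fails in the presence of zero blocks. Kr\"uger and Renfrew \cite{KR} treated centered matrices with an arbitrary variance profile that has support. They proved that the density at the origin is of order $|\tau|^{-\sigma}$ with \emph{singularity degree} $\sigma=\ell/(\ell+2)$, where the integer $\ell\ge0$ is read off from the zero pattern. Kolupaiev \cite{Kol} independently found this exponent for staircase profiles. Microscopic limits at these singularities are studied in \cite{EK}.

Beyond variance profiles, Kargin characterized the centered models whose density is bounded at the origin \cite{Ka1} and determined $\sigma$ for centered models with $d=2$ \cite{Ka2}. The edges of quadratic polynomials were classified in \cite{FKN}. For general polynomials the exponents are rational by a theorem of Shlyakhtenko and Skoufranis \cite{SS}, which does not say which rationals occur. The recent proof of bulk universality for noncomposite polynomials \cite{GHW} leaves out a finite set of exceptional energies.

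In this work we determine the singularity degree for all data in \eqref{MDE}, for all matrix polynomials and at all energies. The law $\sigma=\ell/(\ell+2)$ survives, but $\ell$ now ranges over $\{-\frac23,-\frac12,-\frac13,-\frac16,0,\frac16,\dots\}$. The reason is that each model is assembled from irreducible pieces of four types, which contribute $0$, $\frac13$, $\frac12$ or $1$ to $\ell+1$. In particular, the density never vanishes faster than a square root on both sides of a non-isolated point of its support. The only vanishing exponents besides $\frac12$ and $\frac13$ are $\frac15$ and $\frac1{11}$.

Our starting point is a variational formula for the Fuglede--Kadison determinant. It was proposed by Speicher as an extension of \cite{MS}, and was proved by Kargin \cite{Ka3} and independently by Yin (see the account in \cite{Ka3}). The geodesic convexity of the functional is also from \cite{Ka3}. We use the balanced polar decomposition of \cite{AEK19} and the cubic equation of \cite{AEK17,AltEK}. Irreducibility serves as a substitute for flatness also in \cite{GHW}. Our normal form is a version of the local quiver of \cite{LP}, and weighted filtrations govern a different asymptotic problem for quivers in \cite{HKKP}. The special weight at cusps was suggested by the anomalous eigenvector overlaps of \cite{EHR}. The new ingredients are a sharp stability estimate for near minimizers of the functional and its use for reducible models.

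\section{Main results}

Let $s_1,\dots,s_d$ be free standard semicircular elements in a tracial $W^*$-probability space with trace $\varphi$.

\begin{theorem}[Classification of singularities]\label{thm:main}
Let $P$ be a self-adjoint matrix whose entries are polynomials in $s_1,\dots,s_d$, let $\rho$ be its distribution and let $E\in\R$. On a punctured neighbourhood of $E$ the measure $\rho$ has a density. Either this density vanishes near $E$, or there is an $\ell\in\frac16\mathbb Z$ with $\ell\ge-\frac23$ such that the limits
\[
c_\pm=\lim_{\tau\downarrow0}\tau^{\sigma}\rho(E\pm\tau),\qquad\sigma=\frac{\ell}{\ell+2},
\]
exist, are finite and are not both zero. Every such $\ell$ occurs for some $P$ of degree one.
\end{theorem}

Thus the mass of the punctured $\tau$-neighbourhood of $E$ is eventually zero or of order $\tau^{12/n}$ for an integer $n\ge8$. To give a formula for $\ell$ we need some preparation.

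A \emph{pencil} is a matrix $L=A_0+\sum_\alpha A_\alpha s_\alpha$ with constant complex coefficients. Sums over $\alpha$ always run from $1$ to $d$. The pencils $L$ and $gLh$, with $g,h$ constant and invertible, are \emph{equivalent}, and $L$ is \emph{self-dual} if it is equivalent to $L^*$. A $K\times K$ pencil is \emph{full} if $\dim(A_0U+\dots+A_dU)\ge\dim U$ for all subspaces $U\subset\C^K$. It is \emph{irreducible} if, in addition, this is strict for $0\ne U\ne\C^K$. Every full pencil is equivalent to a block upper triangular one with irreducible diagonal blocks, its \emph{factors}. Schur's lemma holds \cite{King}: if $gL=L'h$ with $L,L'$ irreducible, then $g,h$ are both zero or both invertible, and for $L=L'$ they are the same scalar.

Put $\Tr=\tr\otimes\varphi$. We measure the size of a matrix $r$ of affiliated operators by
\[
\cE(r):=\Tr\log(1+r^*r).
\]

\begin{proposition}[Types]\label{prp:types}
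For each irreducible pencil $L$ there is a $\beta\in\{0,\frac13,\frac12,1\}$ with $\cE(\eta L^{-1})\asymp\eta^{2/(1+\beta)}$ as $\eta\downarrow0$. If $\beta=0$, then $L^{-1}$ is bounded.
\end{proposition}

In these four cases we call $L$ \emph{regular}, an \emph{edge}, a \emph{cusp} and a \emph{bulk} pencil, respectively. The last three are \emph{singular}. Proposition~\ref{prp:standard} selects in each class $i$ of irreducible pencils a representative $L_i$ of size $k_i$, with type $\beta_i$, together with a matrix $Y_i$. We write $\bar\imath$ for the class of $L_i^*$.

The $k_i\times k_j$ pencils $aL_j+L_ib$, with $a,b$ constant, are the \emph{coboundaries}. In Lemma~\ref{lem:arrows} we construct by linear algebra a basis $(\Lambda_e)$ of a complement to the coboundaries. We regard its elements as \emph{arrows} $e:i\to j$. Each arrow has an \emph{excess} $\delta_e$:
\begin{equation}\label{excess}
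\delta_e=\begin{cases}1&\text{for one arrow $i\to\bar\imath$ at each singular $i$},\\
\frac12&\text{for one further arrow $i\to i$ at each cusp $i$},\\
0&\text{for all other arrows}.\end{cases}
\end{equation}

Let $L^0=\bigoplus_{p=1}^nL_p$ be an ordered direct sum of representatives and $Y=\bigoplus_pY_p$. Every block upper triangular pencil with diagonal $L^0$ is uniquely of the form
\begin{equation}\label{LN}
L[N]:=L^0+N+\sum_\alpha N_\alpha YN_\alpha,
\end{equation}
where $N=N_0+\sum_\alpha N_\alpha s_\alpha$ is strictly block upper triangular. If the class $i$ occurs $m_i$ times, we identify $\C^K$ with $\bigoplus_i\C^{k_i}\otimes\C^{m_i}$. We call $N$ \emph{reduced} if $N=\sum_e\Lambda_e\otimes\xi_e$ with matrices $\xi_e\in\C^{m_i\times m_j}$ for $e:i\to j$.

\begin{lemma}[Normal form]\label{lem:normal}
Every full pencil is equivalent to some $L[N]$ with $N$ reduced. If $gL[N]=L[N']h$ with $N,N'$ reduced, then $g=h=\bigoplus_i1\otimes c_i$ and $c_i\xi_e=\xi'_ec_j$ for all $e:i\to j$.
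\end{lemma}

\begin{definition}[Length]
For a path $\gamma$ with vertices $i_0,\dots,i_k$ and arrows $e_1,\dots,e_k$, where $k\ge0$, put
\[
|\gamma|:=\beta_{i_0}+\dots+\beta_{i_k}+\delta_{e_1}+\dots+\delta_{e_k},\qquad\xi_\gamma:=\xi_{e_1}\cdots\xi_{e_k},
\]
with $\xi_\gamma=1$ if $k=0$. The path \emph{connects} two constant matrices $u,v$ if $u(T\otimes\xi_\gamma)v\ne0$ for some $T\in\C^{k_{i_0}\times k_{i_k}}$.
\end{definition}

Every matrix of rational functions of $s_1,\dots,s_d$ can be written as $uL^{-1}v$ with $L$ full and $u,v$ constant \cite{CR,MSY}.

\begin{theorem}[Singularity degree]\label{thm:degree}
Let $r=uL[N]^{-1}v\ne0$ with $N$ reduced, and let $\beta$ be the maximal length of a path connecting $u$ and $v$. Then
\[
\cE(\eta r)\asymp\eta^{2/(1+\beta)}\qquad\text{as }\eta\downarrow0,
\]
and $r$ is bounded if and only if $\beta=0$. The Moore--Penrose inverse of $P-E$ is rational. Taking it for $r$, the second alternative of Theorem~\ref{thm:main} holds exactly when $\beta>0$, and then $\ell=\beta-1$.
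\end{theorem}

In particular, if $P-E$ is a full pencil, then $\ell+1$ is the maximal length of a path with $\xi_\gamma\ne0$ in its normal form. The \emph{Loewy length} of a full pencil is the least number of diagonal blocks in an equivalent block triangular pencil whose diagonal blocks are direct sums of irreducible pencils.

\begin{corollary}[Centered models]\label{cor:centered}
Let $H=\sum_\alpha H_\alpha s_\alpha$ be Hermitian and full with Loewy length $\ell+1$. Then $\lim_{\tau\to0}|\tau|^{\ell/(\ell+2)}\rho(\tau)$ exists and is positive and finite.
\end{corollary}

For variance profiles this is the main theorem of \cite{KR}, see Appendix~\ref{sec:examples}. For $d=2$ it gives the exponent of \cite{Ka2}.

\begin{remark}
By Theorem~\ref{thm:degree}, a rational function that lies in $L^{3/2}$ is bounded. This improves the $L^2$ criterion of \cite{Mi}, and $(2+s_1)^{-1}$ shows that $\frac32$ is optimal. We do not compute $c_\pm$, nor the exponent on a side where $c_\pm=0$. The condition number conjecture of \cite{KR}, which concerns finite matrices, is not addressed here.
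\end{remark}

Section~\ref{sec:var} contains the variational principle. Irreducible pencils are analysed in Section~\ref{sec:irr} and triangular ones in Section~\ref{sec:tri}. The two theorems and the corollary are proved in Section~\ref{sec:proofs}. The appendices contain examples and two elementary lemmas.

\subsection*{Notation}
For constant matrices, $\tr$ is the unnormalized trace, $\ip Z{Z'}=\tr Z^*Z'$ and $|Z|^2=\ip ZZ$. Norms of linear maps on matrices, and inequalities between such maps, refer to this scalar product. We put $\cC_\Pi Z=\Pi Z\Pi$, $\{h,Z\}=hZ+Zh$ and $\E=\mathrm{id}\otimes\varphi$. Objects may depend on a parameter $t\downarrow0$, while dimensions and representatives stay fixed. The constants in $\lesssim$ and $\asymp$ do not depend on $t$, and for Hermitian matrices these relations refer to the positive semidefinite order. The standard inequalities for generalized singular numbers \cite{FK} give
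\begin{equation}\label{Eineq}
\cE(r+r')\lesssim\cE(r)+\cE(r'),\qquad\cE(arb)\le\max(1,\|a\|\|b\|)^2\,\cE(r).
\end{equation}

\section{Variational principle}\label{sec:var}

Given a $K\times K$ pencil $L$, we write $H=\mtwo0L{L^*}0=H_0+\sum_\alpha H_\alpha s_\alpha$ for its Hermitization and define $\cS$ as in \eqref{MDE}. A matrix is \emph{even} or \emph{odd} if it commutes or anticommutes with $\Gamma=1\oplus(-1)$. For even $B=B_1\oplus B_2>0$ the matrix $M=\E(H-\ii B)^{-1}$ is the unique solution with $\im M>0$ of
\begin{equation}\label{Dyson}
M^{-1}+\cS M=H_0-\ii B,
\end{equation}
see \cite{HRS}. Since $\Gamma M\Gamma=-M^*$, the matrix $X=\re M$ is odd and $V=\im M$ is even. Let $F(B)=\frac12\Tr\log(H+\ii B)(H-\ii B)$. If $F(0)>-\infty$, then $L$ has trivial kernel, and multiplicativity of the Fuglede--Kadison determinant gives
\begin{equation}\label{FE}
F(B)-F(0)=\cE(B_2^{1/2}L^{-1}B_1^{1/2}).
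\end{equation}

An even matrix $\Pi=\Pi_1\oplus\Pi_2>0$ is \emph{feasible} if $\pm\cS<\cC_\Pi$, and \emph{normalized} if $\det\Pi_1=\det\Pi_2$. For feasible $\Pi$ put
\[
\Phi(\Pi,B):=\tfrac12\ip{H_0}{(\cC_\Pi+\cS)^{-1}H_0}+\tfrac12\ip B{(\cC_\Pi-\cS)^{-1}B}+\log\det\Pi-K .
\]
A \emph{gauge transformation} by an invertible matrix $G=g\oplus h^*$ replaces $L$ by $gLh$ and $(H,B,\Pi,M)$ by $(GHG^*,GBG^*,G\Pi G^*,G^{-*}MG^{-1})$. It adds the same constant to $F$ and $\Phi$. The \emph{central} transformations $G=c\oplus c^{-1}$, $c>0$, fix $H$ and $X$. By the gauge $\Pi=1$ we mean $G=\Pi^{-1/2}$.

The following is a regularized form of the formula in \cite{Ka3}. We include a short proof by characteristics.

\begin{proposition}[Variational principle]\label{prp:var}
We have $F(B)\le\Phi(\Pi,B)$ for all feasible $\Pi$ and all even $B\ge0$. For $B>0$ the positive solution $\Pi_B$ of $\Pi V\Pi=B+\cS V$ is feasible and gives equality. In the gauge $\Pi_B=1$,
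\begin{equation}\label{balanced}
XV=VX,\qquad X^2+V^2=1,\qquad H_0=(1+\cS)X,\qquad B=(1-\cS)V.
\end{equation}
\end{proposition}

\begin{proof}
We may assume $\Pi=1$ and, by continuity, $B>0$. For $\epsilon\in[0,1]$ and $\im a<0$, define $F_\epsilon(a)$, $\Phi_\epsilon(a)$ and $M$ by replacing $(H_0-\ii B,H_\alpha)$ with $(a,\sqrt\epsilon H_\alpha)$. Put $M'=(1+\epsilon\cS)^{-1}\re a-\ii(1-\epsilon\cS)^{-1}\im a$. By \eqref{Dyson},
\[
\dd F_\epsilon=\re\tr(M\,\dd a)-\tfrac12\re\tr(M\cS M)\,\dd\epsilon,
\]
and direct differentiation gives the same formula for $\dd\Phi_\epsilon$ with $M'$ in place of $M$. Solve $\dot a=\frac12\cS(M+M')$ backwards from $a_1=H_0-\ii B$. Since $\im M,\im M'\ge0$, we have $\im a_\epsilon\le-B$. So $M$ stays bounded and the solution exists on $[0,1]$. Along it $F_\epsilon-\Phi_\epsilon$ is constant, and at $\epsilon=0$ it equals $\log|\det a_0|-\frac12|a_0|^2+K\le0$.

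In the gauge $\Pi_B=1$ we have $V=-\im M^{-1}=(V+XV^{-1}X)^{-1}$, that is, $V^{-2}=1+(V^{-1/2}XV^{-1/2})^2$. Hence $V$ commutes with $X$, the matrix $M$ is unitary, and \eqref{Dyson} becomes \eqref{balanced}. Feasibility follows from $\cS V<V$ and Lemma~\ref{lem:pos}(i). The flow is now $a_\epsilon=M^*+\epsilon\cS M$ with $M'=M$ constant. As $a_0$ is unitary, equality holds.
\end{proof}

\section{Irreducible pencils}\label{sec:irr}

Throughout this section $L$ is irreducible.

\begin{lemma}[Compactness]\label{lem:compact}
If $\Pi$ is feasible and normalized and $\Phi(\Pi,0)\le C$, then $\Pi\asymp1$.
\end{lemma}

\begin{proof}
Let $g_1\ge\dots\ge g_K$ and $h_1\ge\dots\ge h_K$ be the eigenvalues of $g=\Pi_1^{-1/2}$ and $h=\Pi_2^{-1/2}$. Let $\lambda$ be the largest norm of a coefficient of $gLh$. By irreducibility, no unitary changes of basis produce a zero $a\times b$ block in $L$ with $a,b\ge1$ and $a+b\ge K$. Compactness of the unitary group gives $g_ah_b\lesssim\lambda$ for these $a,b$, so $\det gh\lesssim\lambda^K$. Feasibility bounds the $gA_\alpha h$ for $\alpha\ge1$, and $C\ge\frac12|gA_0h|^2-2\log\det gh-K$. Hence $\lambda\lesssim1$ and $\det gh\gtrsim1$. It follows that $g_ah_{K+1-a}\asymp1$, while $g_ah_{K-a}\lesssim1$. Thus $g\asymp g_1$ and $h\asymp1/g_1$, and the normalization gives $g_1\asymp1$.
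\end{proof}

Given the type $\beta$, we use the scales
\[
\kappa=t^\beta,\qquad\eta=(t\kappa)^{1/2},\qquad\theta=(t/\kappa)^{1/2}.
\]

\begin{proposition}[Standard form]\label{prp:standard}
After an equivalence there are $\beta\in\{0,\frac13,\frac12,1\}$ and commuting matrices $0\le Y\le1$ and $f>0$ with the following properties. We put $X^0=\mtwo0YY0$ and write $f$ also for $f\oplus f$.
\begin{enumerate}
\item[(a)] $A_0=Y+\sum_\alpha A_\alpha YA_\alpha$, that is, $H_0=(1+\cS)X^0$. If $\beta=0$, then $f=1$, $\|\cS\|<1$, $H^{-1}$ is bounded and $X^0=\E H^{-1}$. If $\beta>0$, then $\cS f=f$. If $\beta=1$, then $Y^2+f^2=1$, and otherwise $Y=1$.
\item[(b)] If $L$ is self-dual, then $L^*=JLJ$ for a Hermitian unitary $J$ commuting with $Y$ and $f$. For $0<\beta<1$, we have $\beta=\frac13$ if and only if $L$ is self-dual and $\tr Jf^3\ne0$.
\item[(c)] There are even matrices $B_t\asymp\eta$ such that $\Pi_t:=\Pi_{B_t}$ is normalized and tends to $1$, and the solution $X_t+\ii V_t$ of \eqref{Dyson} satisfies
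\[
|X_t-X^0|\lesssim\theta,\qquad V_t\asymp\theta,\qquad F(B_t)-F(0)\asymp t .
\]
If $\beta>0$, then $V_t/|V_t|\to f/|f|$. In the gauge $\Pi_t=1$ we have $1-\|\cS\|\gtrsim\kappa$.
\end{enumerate}
\end{proposition}

Proposition~\ref{prp:types} follows from (a), (c), \eqref{Eineq} and \eqref{FE}.

\begin{proof}
\emph{Step 1: The limit.} If $gL=L^*h$ is an equivalence, then its adjoint and Schur's lemma allow us to rescale so that $g=h^*$. Then $gL$ is Hermitian. So we take $L$ Hermitian if it is self-dual.

Let $B=\eta\downarrow0$. Since $\Phi(\Pi_B,0)\le F(B)\lesssim1$, Lemma~\ref{lem:compact} gives $\Pi_B\asymp c\oplus c^{-1}$ for some $c=c(\eta)$. The two diagonal blocks of $V$ have equal traces, because $LL^*$ and $L^*L$ have the same distribution. By \eqref{balanced} the same holds for $\Pi_B^{1/2}V\Pi_B^{1/2}$. Hence $c\asymp1$. So $\Pi_B$ and $M$ are bounded semialgebraic functions of $\eta$, and they converge.

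Choose the gauge in which $\Pi_B\to1$. Then $B=\eta B_0$ with a fixed $B_0>0$, we have $\|\cS\|\le1$, and the limit $X^0+\ii V^0$ satisfies \eqref{balanced} with $B=0$. A unitary gauge transformation makes the off-diagonal block $Y$ of $X^0$ positive semidefinite. In the self-dual case that block was Hermitian, and the transformation is left multiplication of $L$ by its sign $J$. So $JL$ is Hermitian. Both blocks of $V^0$ now equal $(1-Y^2)^{1/2}$.

Suppose $V^0\ne0$. Since $\cS V^0=V^0$, the range of $(1-Y^2)^{1/2}$ is invariant under all $A_\alpha$, $\alpha\ge1$. It is invariant under $Y$, hence under $A_0$, so it is $\C^K$. We put $f=(1-Y^2)^{1/2}$ and $\beta=1$.

Suppose $V^0=0$. Then $Y=1$ and $A_0=1+\sum_\alpha A_\alpha^2$, so $A_1,\dots,A_d$ have no common nontrivial invariant subspace. Consider the contraction $\Psi Z=\sum_\alpha A_\alpha ZA_\alpha^*$. If its spectral radius is less than one, the same holds for $\cC_{X^0}\cS$, and the linearization $\cS-\cC_{X^0}$ of \eqref{Dyson} is invertible. Then $M$ extends analytically to $\ii B=zB_0$ for small $z$, and it is Hermitian for real $z$. Hence $H$ is invertible and $V\asymp\eta$. We put $\beta=0$.

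Otherwise, by the Perron--Frobenius theorem \cite{EH}, the fixed points of $\Psi$ are the multiples of some $f>0$. As $\Psi$ is a contraction, its adjoint has the same fixed points. Thus $\cS f=f$, and $JfJ=f$ in the self-dual case.

\step{2: Edges and cusps} We continue with the last case. If $L$ is self-dual, then $H-\ii B$ is unitarily equivalent to $(JL-\ii\eta b_0)\oplus(-JL-\ii\eta b_0)$ with some $b_0>0$. Within this step we then replace $H$ and $B_0$ by $JL$ and $b_0$. If $L$ is not self-dual, we keep $H$, put $J=X^0$ and arrange $\tr\Gamma B_0f=0$ by a central transformation. In both cases $M\to J$, $J^2=1$, $Jf=fJ$, $H_0=J+\cS J$ and $\cS f=f$.

The kernel of $\cC_J-\cS$ is spanned by $f$ in the first case and by $f,\Gamma f$ in the second. Indeed, an odd element would give a solution of $Z=\sum_\alpha A_\alpha ZA_\alpha$, and Lemma~\ref{lem:pos}(ii) would make $L$ self-dual. Write $\Delta=M-J=\Theta f+\Delta_\perp$ with $\Delta_\perp\perp f$. In the second case also $\tr\Gamma B_0\Delta_\perp=0$, by the equality of traces in Step~1. So $\cC_J-\cS$ is injective on the subspace in which $\Delta_\perp$ lies. Equation \eqref{Dyson} reads
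\[
(\cC_J-\cS)\Delta=\ii\eta B_0+J\Delta J\Delta J-J\Delta J\Delta J\Delta J+O(|\Delta|^4).
\]
Thus $\Delta_\perp=O(\eta+|\Theta|^2)$, and pairing with $f$ gives
\[
\ii\eta\tr B_0f+\Theta^2\tr Jf^3=O(|\Theta|^3+\eta|\Theta|+\eta^2).
\]
If $\tr Jf^3\ne0$, then $|\Theta|\asymp|\im\Theta|\asymp\eta^{1/2}$, and we put $\beta=\frac13$.

Now let $\tr Jf^3=0$, which is automatic in the second case. Then $\Delta_\perp=\Theta^2y+O(\eta+|\Theta|^3)$, where $y=y^*$ solves $(\cC_J-\cS)y=Jf^2$. Therefore
\[
\ii\eta\tr B_0f+\psi\Theta^3=O(|\Theta|^4+\eta|\Theta|+\eta^2),\qquad\psi=2\ip{Jf^2}y-|Jf^2|^2=|y|^2-|\cS y|^2 ,
\]
where we used $Jf^2=y-\cC_J\cS y$. Suppose $\psi=0$. By Lemma~\ref{lem:pos}(ii), $y=fc$ and $\cS y=fc'$ with $H_\alpha c=c'H_\alpha$ and $H_\alpha c'=cH_\alpha$. The equation for $y$ becomes $f=Jc-c'J$, and then
\[
H_0c-c'H_0=f+\cS(Jc'-cJ)=f-\cS f=0 .
\]
So $Hc=c'H$. In both cases Schur's lemma gives $Jc=c'J$, contradicting $f>0$. Hence $\psi>0$ and $|\Theta|\asymp|\im\Theta|\asymp\eta^{1/3}$. We put $\beta=\frac12$.

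\step{3: Conclusion} Set $t=\eta^{2/(1+\beta)}$. In every case we have found $V\asymp\theta$ and $|X-X^0|\lesssim\theta$, and $V/|V|\to f/|f|$ if $\beta>0$. The relation $\Pi_BV\Pi_B=M^{-1}VM^{-*}$ shows that $\Pi_B\to1$ also after the central transformation of Step~2. A further central transformation, tending to $1$, normalizes $\Pi_B$ and defines $B_t$. Integrating $\partial_\eta F(\eta B_0)=\tr B_0V$ gives $F(B_t)-F(0)\asymp t$. Finally, in the gauge $\Pi_t=1$ we have $\cS V=V-B\le(1-c\kappa)V$. Lemma~\ref{lem:pos}(i) gives the last claim of (c), and in the limit it gives $\|\cS\|<1$ if $\beta=0$.
\end{proof}

We fix a standard form in each class. If $L_i$ is not self-dual, we choose $L_{\bar\imath}=L_i^*$ and from now on put $J_i=1$. Thus always $L_{\bar\imath}=J_iL_i^*J_i$.

The next lemma describes all near minimizers of $\Phi$. For feasible $\Pi$ let
\[
X_\Pi:=(\cC_\Pi+\cS)^{-1}H_0,\qquad\|Z\|_\Pi^2:=\ip Z{(\cC_\Pi-\cS\cC_\Pi^{-1}\cS)Z}.
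\]
Note that $X_{\Pi_t}=X_t$. The norm is gauge invariant when $Z$ transforms like $M$.

\begin{lemma}[Stability]\label{lem:stab}
Let $L$ be in standard form, and let $\Pi$ be feasible and normalized with $\Phi(\Pi,0)-F(0)\lesssim t$. Then $\Pi\asymp1$ and
\begin{equation}\label{stabX}
\|X_\Pi-X_t\|_\Pi^2\lesssim t,\qquad\ip{X_t-X^0}{(1-\cS^2+\kappa)(X_t-X^0)}\lesssim t.
\end{equation}
If $L$ is singular, then for all $c\ge0$ commuting with $H_1,\dots,H_d$,
\begin{equation}\label{stabPi}
|\Pi-1|^2\lesssim\kappa,\qquad0\le\tr\big((\Pi-1)fcf\big)\lesssim\kappa|c|.
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:compact} gives $\Pi\asymp1$. Suppose first that $L$ is regular, and put $\cQ=\cC_\Pi+\cS$ and $\zeta=X_\Pi-X^0$. Apply Proposition~\ref{prp:var} with $H_0+b$ in place of $H_0$, for small odd Hermitian $b$. This changes $F(0)$ by $\ip b{X^0}+O(|b|^2)$. Hence $-\ip b\zeta\lesssim t+\ip b{\cQ^{-1}b}$. The choice $b=-\sqrt t\,\cQ\zeta/\ip\zeta{\cQ\zeta}^{1/2}$ gives $\|\zeta\|_\Pi^2\le2\ip\zeta{\cQ\zeta}\lesssim t$. Since $|X_t-X^0|^2\lesssim t$, this proves \eqref{stabX}.

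Now let $L$ be singular. In Steps 1--3 we use the gauge $\Pi_t=1$, so that $X=X_t$ and $V=V_t$ satisfy \eqref{balanced}. Write $\Pi=e^{-h}$ with $h$ even and $\tr\Gamma h=0$, and put
\[
\cU=\{h,\cdot\},\qquad\cC=\cC_\Pi=e^{-\cU},\qquad w=\cU X,\qquad\zeta=X_\Pi-X=(\cC+\cS)^{-1}(1-\cC)X.
\]
We will use the hypothesis only in the form $\Phi(e^{-h},0)-\Phi(1,0)\le Ct$.

\step{1: Convexity} This inequality persists when $h$ is replaced by $xh$ with $x\in[0,1]$. Indeed, $e^{-xh}$ is feasible by the three lines theorem. With $\cC_x=e^{-x\cU}$ and $\mathcal R=(\cC_x+\cS)^{-1}$ we have $\partial_x^2\mathcal R=\mathcal R\cU\cC_x(2\mathcal R-\cC_x^{-1})\cC_x\cU\mathcal R\ge0$, so $\Phi(e^{-xh},0)$ is convex in $x$. By continuity in $x$ we may therefore assume
\begin{equation}\label{boot}
|h|\le\epsilon_0,\qquad|h|^3|w|^2\le t
\end{equation}
for a small constant $\epsilon_0$, provided we deduce that both inequalities are strict.

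\step{2: Two inequalities} Let $q=\ip\zeta{(\cC+\cS)\zeta}$. Completing the square and using $X^2+V^2=1$, we find
\[
2\Phi(\Pi,0)-2\Phi(1,0)=\ip X{(1-\cC-\cU)X}+q-\ip V{\cU V}.
\]
By the definition of $\|\cdot\|_\Pi$ and by $\cS\le1$, respectively,
\[
q=\tfrac12\|\zeta\|_\Pi^2+\tfrac12\ip X{(1-\cC)^2\cC^{-1}X},\qquad q\ge\ip X{(1-\cC)^2(1+\cC)^{-1}X}.
\]
We combine these with weights $\frac13$ and $\frac23$. The terms in $X$ add up to $\ip X{\chi(\cU)X}$, where $\chi(x)=\frac13\sinh x+\frac43\tanh\frac x2-x=O(x^5)$. With \eqref{boot} we obtain
\begin{equation}\label{D1}
\tfrac16\|\zeta\|_\Pi^2-\ip V{\cU V}\le C't .
\end{equation}
Next test $\cS\le\cC$ on $Z=e^{\cU/2}V$. This gives $|Z|^2-|V|^2\le\ip Z{(1-\cS)Z}$. We expand both sides to second order in $h$ and use $(1-\cS)V=B_t$ and $\theta\eta=t$. The result is
\begin{equation}\label{D2}
-\ip V{\cU V}\ge\tfrac14\ip{\cU V}{(1+\cS)\cU V}-C'(t+\theta^2|h|^3).
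\end{equation}
Finally, $(\cC-\cS\cC^{-1}\cS)\zeta=(\cC-\cS)(\cC^{-1}-1)X$ shows that
\begin{equation}\label{D3}
|(1-\cS)w|\lesssim\|\zeta\|_\Pi+|h||w|.
\end{equation}

\step{3: Coercivity} We claim that
\begin{equation}\label{coerc}
|h|\lesssim\theta^{-1}|(1+\cS)\cU V|+|(1-\cS)w|.
\end{equation}
By Proposition~\ref{prp:standard}(c) it suffices to check injectivity in the limit $t=0$. So let $(1+\cS)\{h,f\}=0$ and $(1-\cS)\{h,X^0\}=0$. By Lemma~\ref{lem:pos}(ii), the injective map $c\mapsto\{c,f\}$ sends the anticommutant of $H_1,\dots,H_d$ into $\ker(1+\cS)$, and the two spaces have equal dimension. Hence $\{h,H_\alpha\}=0$, and then $\{h,H_0\}=(1-\cS)\{h,X^0\}=0$. By Schur's lemma $h$ is a multiple of $\Gamma$, so $h=0$.

For small $\epsilon_0$, the estimates \eqref{D1}--\eqref{coerc} yield
\begin{equation}\label{D4}
\|\zeta\|_\Pi^2+\theta^2|h|^2+|\ip V{\cU V}|\lesssim t.
\end{equation}
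Thus $|h|^2\lesssim\kappa$. If $\beta\ge\frac12$, then $|h|^3|w|^2\lesssim t^{5/4}$, and \eqref{boot} is strict.

For an edge we have $\theta=t^{1/3}$ and need a better bound on $w$. From $X^2+V^2=1$ we get $XwX-w=O(\theta^2)$ and $\tr wXV^2=\ip V{\cU V}+O(\theta^4)=O(t)$. In the limit $t=0$, an odd Hermitian $w$ with $\cS w=w=X^0wX^0$ is a multiple of $\mtwo0{fJ}{fJ}0$, by Lemma~\ref{lem:pos}(ii) and Schur's lemma. On this line $\tr wX^0f^2$ does not vanish, because $\tr Jf^3\ne0$. Hence
\[
|w|\lesssim|(1-\cS)w|+|XwX-w|+\theta^{-2}|\tr wXV^2|\lesssim t^{1/3}+|h||w|.
\]
So $|h|^3|w|^2\lesssim t^{7/6}$, and \eqref{boot} is strict again. This proves \eqref{D4} in general.

\step{4: Return to the standard form} In gauge invariant terms, \eqref{D4} gives the first bound in \eqref{stabX}, as well as
\[
|\Pi-\Pi_t|^2\lesssim\kappa,\qquad\ip{V_t}{(\cC_\Pi-\cS)V_t}\lesssim t .
\]
These bounds apply uniformly to $\Pi=\Pi_{t'}$ with $t'\le t$. Letting $t'\downarrow0$, they hold for $\Pi=1$ with $X^0$ in place of $X_\Pi$. Together with $\kappa\theta^2=t$, this proves the second bound in \eqref{stabX} and the first in \eqref{stabPi}. It also shows that $V_t/|V_t|=f'+O(\sqrt\kappa)$, where $\cS f'=f'$ and $f'\to f/|f|$. For the given $\Pi$ we conclude that $\ip{f'}{(\cC_\Pi-\cS)f'}\lesssim\kappa$, and so $\tr(\Pi-1)f'^2\le C\kappa$.

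Lemma~\ref{lem:pos}(i), applied to the tuples $\Pi^{-1/2}H_\alpha\Pi^{-1/2}$ and $H_\alpha$, gives $|\ip Z{\cS Z}|\le\tr Z^*\Pi Z$. Taking $Z=f'c^{1/2}$ shows that $c\mapsto\tr((\Pi-1)f'cf')$ is a positive functional on the commutant of $H_1,\dots,H_d$. Its norm is its value at $c=1$. Since $f=f'c_0$ for a bounded $c_0$ in the commutant, \eqref{stabPi} follows.
\end{proof}

\section{Triangular pencils}\label{sec:tri}

Let $L=L[N]$ be as in \eqref{LN}, where $N$ may depend on $t$ and need not be reduced. The determinant of a block triangular matrix is the product of those of its diagonal blocks, so $F(0)=\sum_pF_p(0)>-\infty$. Matrices of the Hermitization are divided into blocks $(p,q)$ according to the factors. Let $\cS^0$ belong to $L^0$, and let $X^0$, $\kappa$ and $D$ be the block diagonal matrices with blocks $X^0_p$, $\kappa_p$ and $\eta_p$. Put
\[
\cQ_\pm=1\pm\cS^0+\{\kappa,\cdot\},\qquad\|Z\|_*^2=\ip Z{(1-(\cS^0)^2)Z+\{\kappa,Z\}}\le2\ip Z{\cQ_\pm Z}.
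\]
The quadratic term in \eqref{LN} is chosen so that $\wh R:=H_0-(1+\cS)X^0$ is linear in $N$. It is the Hermitization of the matrix $R(N)$ with blocks
\[
R(N_{pq})=N_{0,pq}-\sum_\alpha\big(A^p_\alpha Y_pN_{\alpha,pq}+N_{\alpha,pq}Y_qA^q_\alpha\big),
\]
where $A^p_\alpha$ are the coefficients of $L_p$.

\begin{definition}[Tame and small]
The pencil $L$ is \emph{tame} if $\cE(D^{1/2}L^{-1}D^{1/2})\lesssim t$. The pencil $N$ is \emph{small} if for all $\alpha\ge1$ and all $Z,Z'$,
\begin{align}
|N_{\alpha,pq}|&\lesssim(\kappa_p\kappa_q)^{1/4},\tag{S1}\\
|\ip{Z'}{(\cS-\cS^0)Z}|&\lesssim\|Z'\|_*\|Z\|_*,\tag{S2}\\
|\ip Z{\wh R}|^2&\lesssim t\,\ip Z{\cQ_+Z}.\tag{S3}
\end{align}
\end{definition}

\begin{proposition}[Rescaling]\label{prp:rescale}
\begin{enumerate}
\item[(a)] If $N$ is small, then $L[N]$ is tame.
\item[(b)] Let $B_1,B_2\ge0$ satisfy $\cE(B_2^{1/2}L^{-1}B_1^{1/2})\lesssim t$. Then there are block upper triangular $g,h$, with $g_{pp}=h_{pp}^{-1}$ positive scalars, such that $gLh=L[N']$ with $N'$ small, $gB_1g^*\lesssim D$ and $h^*B_2h\lesssim D$.
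\end{enumerate}
\end{proposition}

\begin{proof}
For block diagonal $\Pi=\bigoplus_p\Pi_p$ we define $X_\Pi$ and $\|\cdot\|_\Pi$ with respect to $L^0$.

\step{1: Comparison of forms} Suppose that each $\Pi_p$ is as in Lemma~\ref{lem:stab}. We claim that
\begin{equation}\label{forms}
\cC_\Pi\pm\cS^0\lesssim\cQ_\pm,\qquad\|Z\|_\Pi\lesssim\|Z\|_*,\qquad\|X_\Pi-X^0\|_\Pi^2\lesssim t,
\end{equation}
and that $\cC_\Pi\pm\cS^0\asymp\cQ_\pm$ if $\Pi_p=\Pi_{p,t}$ for all $p$.

Let $Z$ lie in the block $(p,q)$ and put $k=\kappa_p+\kappa_q$. If $p$ or $q$ is regular, then $\cQ_\pm\asymp1$ on this block. Otherwise split $Z=Z_0+Z_1$ orthogonally with $Z_0\in\ker(1\pm\cS^0)$, so that $\ip Z{\cQ_\pm Z}\asymp k|Z|^2+|Z_1|^2$. By Lemma~\ref{lem:pos}(ii), $Z_0Z_0^*=f_pcf_p$ and $Z_0^*Z_0=f_qc'f_q$ with $c,c'\ge0$ in the respective commutants. So \eqref{stabPi} gives
\[
|\ip Z{(\cC_\Pi-1)Z}|\lesssim k|Z|^2+\sqrt k\,|Z||Z_1|.
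\]
This proves the first bound. For $\Pi_p=\Pi_{p,t}$ we also have $\cC_\Pi\pm\cS^0\gtrsim k$, by Proposition~\ref{prp:standard}(c) and Lemma~\ref{lem:pos}(i), and the reverse bound follows. The second bound in \eqref{forms} comes from the parallel sum identity
\[
\tfrac12\|Z\|_\Pi^2=\min_{Z=Z_++Z_-}\big(\ip{Z_+}{(\cC_\Pi+\cS^0)Z_+}+\ip{Z_-}{(\cC_\Pi-\cS^0)Z_-}\big),
\]
on splitting $Z$ according to the sign of $\cS^0$. The third then follows from \eqref{stabX}.

\step{2: Splitting of the functional} Let $\Pi$ be block diagonal and feasible. Compressing to a diagonal block shows that each $\Pi_p$ is feasible. Since $X_\Pi$ is odd and block diagonal and $L$ is triangular, $\ip{X_\Pi}{\cS X_\Pi}=\ip{X_\Pi}{\cS^0X_\Pi}$. Completing the square around $X_\Pi$ gives
\begin{equation}\label{split}
\begin{split}
\Phi(\Pi,B)-F(0)={}&\sum_p\big(\Phi_p(\Pi_p,0)-F_p(0)\big)\\&+\tfrac12\ip{R_\Pi}{(\cC_\Pi+\cS)^{-1}R_\Pi}+\tfrac12\ip B{(\cC_\Pi-\cS)^{-1}B},
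\end{split}
\end{equation}
where $R_\Pi=\wh R-(\cS-\cS^0)(X_\Pi-X^0)$. By Proposition~\ref{prp:var}, every term on the right is nonnegative.

\step{3: Proof of (a)} Conjugation by $\bigoplus_p\epsilon^{-p}$, with a fixed $\epsilon>0$, multiplies $N_{pq}$ by $\epsilon^{q-p}$ and does not affect tameness. So we may assume that the constant in (S2) is small. Take $\Pi_p=\Pi_{p,t}$. By Step~1, $\cC_\Pi\pm\cS\gtrsim\cQ_\pm$, so $\Pi$ is feasible. Consider \eqref{split} with $B=D\oplus D$. The sum is $O(t)$ by Proposition~\ref{prp:standard}(c). The next term is $O(t)$ by (S2), (S3) and the second bound in \eqref{stabX}. The last is $O(\sum_p\eta_p^2/\kappa_p)=O(t)$. Proposition~\ref{prp:var} and \eqref{FE} give the claim.

\step{4: Proof of (b)} Adding a sufficiently small multiple of the identity, we may assume $B=B_1\oplus B_2>0$. By Gram--Schmidt, a gauge transformation with unipotent block upper triangular $g,h$ makes $\Pi=\Pi_B$ block diagonal. Central transformations in each block then normalize all $\Pi_p$. Neither operation changes $L^0$, and we keep our notation for the transformed objects. The left side of \eqref{split} equals $F(B)-F(0)\lesssim t$, so each term on the right is $O(t)$. In particular Step~1 applies.

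Regard $f_p$ as a matrix supported in the block $(p,p)$. By \eqref{forms}, $\ip{f_p}{(\cC_\Pi-\cS)f_p}\lesssim\kappa_p$. The Cauchy--Schwarz inequality for the form $\cC_\Pi-\cS$ gives
\[
\ip{f_p}B^2\lesssim t\kappa_p=\eta_p^2,\qquad\sum_\alpha\tr\big(f_pN_{\alpha,pq}f_qN_{\alpha,pq}^*\big)=\ip{f_p}{\cS f_q}\lesssim(\kappa_p\kappa_q)^{1/2}.
\]
Hence $B_1,B_2\lesssim D$, and (S1) holds.

In the gauge $\Pi=1$, the map $\cS$ is the direct sum of the Hermitizations of the two contractions $W\mapsto\sum_\alpha A_\alpha WA_\alpha$ and $W\mapsto\sum_\alpha A_\alpha WA_\alpha^*$. Each of them is triangular for a suitable ordering of the blocks $(p,q)$, and their diagonal parts make up $\cS^0$. Lemma~\ref{lem:tri}, applied to each pair of blocks, yields
\[
|\ip{Z'}{(\cS-\cS^0)Z}|\lesssim\|Z'\|_\Pi\|Z\|_\Pi .
\]
With \eqref{forms} this gives (S2) and $\cC_\Pi+\cS\lesssim\cQ_+$. It also shows that both summands of $\wh R=R_\Pi+(\cS-\cS^0)(X_\Pi-X^0)$ satisfy the bound (S3).
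\end{proof}

We now construct the arrows. For $e:i\to j$ put $w_e=\frac14(\beta_i+\beta_j)+\frac12\delta_e$.

\begin{lemma}[Arrows]\label{lem:arrows}
Smallness of $N$ is a condition on each block $N_{pq}$ separately, and it depends only on the classes $i,j$ of $L_p,L_q$. There is a $t$-independent basis $(\Lambda_e)$ of a complement to the coboundaries, with excesses as in \eqref{excess}, such that:
\begin{enumerate}
\item[(a)] The block $\sum_ez_e\Lambda_e$ is small if and only if $|z_e|\lesssim t^{w_e}$ for all $e$.
\item[(b)] A small block is the sum of a small block $\sum_ez_e\Lambda_e$ and a coboundary $aL_j+L_ib$ with $|a|+|b|\lesssim(\kappa_i\kappa_j)^{1/4}$.
\item[(c)] The coordinate along the arrow of excess $1$ is $\tr\big(f_iJ_iR(N_{pq})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $p<q$ and write $N$ for $N_{pq}$. Passing to adjoints if necessary, assume $\beta_p\ge\beta_q$, and let $w_0=\frac14(\beta_p+\beta_q)$. For $k_q\times k_p$ matrices $W,W'$ put
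\[
\wt W=\sum_\alpha A^q_\alpha WA^p_\alpha,\qquad\wt W'=\sum_\alpha A^q_\alpha W'A^{p*}_\alpha .
\]
Call $W$ \emph{peripheral} if $|\wt W|=|W|$, and $W'$ peripheral if $|\wt W'|=|W'|$. Likewise, call $Z$ peripheral if $|\cS^0Z|=|Z|$. By Lemma~\ref{lem:pos}(i), nonzero peripheral matrices occur only between singular factors.

\step{1: Linear conditions} We show that smallness means $|\phi(N)|\lesssim t^w$ for the following functionals $\phi$ and weights $w$:
\begin{itemize}
\item the entries of $N_1,\dots,N_d$, with weight $w_0$;
\item $\tr WR(N)$, with weight $\frac12$, raised to $\frac12(1+\beta_q)$ for peripheral $W$;
\item $\sum_\alpha\tr W'A^{p*}_\alpha f_pN_\alpha$, with weight $\frac12\beta_p$, raised to $\frac12(\beta_p+\beta_q)$ for peripheral $W'$.
\end{itemize}
The first line is (S1), and the second is (S3) tested on eigenvectors of $\cS^0$. Given (S1), the part of $\cS-\cS^0$ that is quadratic in the off-diagonal blocks satisfies (S2), since $\|Z\|_*^2\ge\ip Z{\{\kappa,Z\}}$. Up to adjoints, the linear part consists of the forms
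\[
\sum_\alpha\tr\big(Z'^*\mtwo0{N_\alpha}00ZH^r_\alpha\big),
\]
where $r$ is any factor, $Z$ lies in the block $(q,r)$ and $Z'$ in the block $(p,r)$. Take unit eigenvectors $Z,Z'$ of $\cS^0$. If $Z'$ is not peripheral, then $\|Z'\|_*\|Z\|_*\gtrsim\kappa_q^{1/2}\ge t^{w_0}$, so (S2) follows from (S1). If $Z'$ is peripheral, then $Z'=f_pc$ with $H^p_\alpha c=\pm cH^r_\alpha$. Up to a sign, the form then equals the one with $r=p$ and the pair $(Zc^*,f_p)$, and $Zc^*$ is peripheral if $Z$ is. Moreover $\|f_p\|_*\|Zc^*\|_*\lesssim\|Z'\|_*\|Z\|_*$. So only $r=p$ and $Z'=f_p$ matter, and this is the third line.

The listed functionals span the dual of the space of $k_p\times k_q$ pencils. Define the weight of any nonzero functional as the largest $w\ge w_0$ such that it is a combination of listed functionals of weight at least $w$.

\step{2: Functionals vanishing on coboundaries} A functional of weight greater than $w_0$ has the form $\phi(N)=\tr WR(N)+\sum_\alpha\tr W'A^{p*}_\alpha f_pN_\alpha$, with $W'=0$ if $p$ is regular. It determines $W$ and $W'$. For $N=aL_q+L_pb$ we have
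\[
R(N)=aY_q+Y_pb-\sum_\alpha A^p_\alpha(Y_pa+bY_q)A^q_\alpha .
\]
Using $\sum_\alpha A^{p*}_\alpha f_pA^p_\alpha=f_p$ for singular $p$, we see that $\phi$ vanishes on coboundaries if and only if
\begin{equation}\label{dual}
Y_qW-\wt WY_p+\wt W'f_p=0,\qquad WY_p-Y_q\wt W+W'f_p=0.
\end{equation}
If $p$ is singular and $L_q=J_pL_p^*J_p$, then $W=f_pJ_p$, $W'=0$ is a solution. Its weight is $w_0+\frac12$, and it will give the arrow of excess $1$. We look for other solutions.

Suppose $\beta_p<1$. Then $Y_p=Y_q=1$, and \eqref{dual} says $\wt W'=W'$ and $\wt W-W=W'f_p$. If $W'=0$ and $W\ne0$, then Lemma~\ref{lem:pos}(ii) gives $W=f_qc$ with $L_qc=cL_p^*$. By Schur's lemma this is a multiple of the solution above. If $W'\ne0$, then in the same way $L_q=L_p$ and, after scaling, $W'=f_p$. It remains to solve $\wt W-W=f_p^2$. The map $W\mapsto\wt W-W$ is symmetric for the bilinear trace form. Its kernel is $\C f_pJ_p$ if $L_p$ is self-dual and zero otherwise. By Proposition~\ref{prp:standard}(b), a solution exists exactly when $p$ is a cusp. The resulting functional has weight $\frac12=w_0+\frac14$, and it will give the arrow of excess $\frac12$.

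Suppose $\beta_p=1$. If $\beta_q=1$, then a weight above $w_0=\frac12$ forces $W$ and $W'$ to be peripheral. If $\beta_q<1$, then $Y_q=1$, and \eqref{dual} gives
\[
(W,W')=(\wt W,\wt W')\mtwo{Y_p}{f_p}{-f_p}{Y_p}.
\]
The last matrix is unitary, so $W$ and $W'$ are peripheral again. We may thus assume that $q$ is singular. By Lemma~\ref{lem:pos}(ii), $(W,\wt W,W',\wt W')=f_q(c_1,c_1',c_2,c_2')$, where $A^q_\alpha c_1=c_1'A^{p*}_\alpha$ and $A^q_\alpha c_2=c_2'A^p_\alpha$. Now \eqref{dual} reads
\[
Y_qc_1-c_1'Y_p=-c_2'f_p,\qquad Y_qc_1'-c_1Y_p=c_2f_p .
\]
With Proposition~\ref{prp:standard}(a) we obtain
\[
A^q_0c_1-c_1'A^{p*}_0=-c_2'f_p+\sum_\alpha A^q_\alpha c_2f_pA^{p*}_\alpha=0 .
\]
So $L_qc_1=c_1'L_p^*$. By Schur's lemma either $c_1=c_1'=0$, or $L_q=J_pL_p^*J_p$ and $c_1=c_1'\in\C J_p$. In both cases $c_2=0$, and there is no new solution.

\step{3: The basis} Choose a basis of the functionals vanishing on coboundaries that contains the distinguished functionals of Step~2 and is compatible with the filtration by weight. Its other elements have weight $w_0$. Extend it to a compatible basis of all functionals. Let the $\Lambda_e$ be those vectors of the dual basis that correspond to the first group. The remaining dual vectors span the coboundaries. A block is small if and only if each of its coordinates is $O(t^w)$, with $w\ge w_0$ the weight of that coordinate. This proves (a)--(c).
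\end{proof}

Let $a,b$ be supported in the block $(p,q)$ with $p<q$. We call $L\mapsto(1+a)L(1+b)$ an \emph{elementary transformation}. It adds $aL_q+L_pb$ to $N_{pq}$ and otherwise changes only blocks $N_{p'q'}$ with $p'\le p$ and $q'\ge q$.

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
Elementary transformations, applied in order of increasing $q-p$, make $N$ reduced.

Now let $gL[N]=L[N']h$. We show by induction on $q-p$ that $g_{pq}=h_{pq}$ is a scalar, which vanishes unless the two factors agree, and that $(gN-N'h)_{pq}=0$. The quadratic terms contribute the sum over $\alpha$ of
\[
(gN_\alpha-N'_\alpha h)YN_\alpha+N'_\alpha(hY-Y'g)N_\alpha+N'_\alpha Y'(gN_\alpha-N'_\alpha h).
\]
Its block $(p,q)$ involves only earlier blocks of the brackets, so it vanishes. Hence
\[
(g_{pq}L_q-L'_ph_{pq})+(gN-N'h)_{pq}=0 .
\]
The first summand is a coboundary. The second lies in the span of the arrows, by the induction hypothesis. So both vanish, and Schur's lemma completes the step.
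\end{proof}

The reduction to normal form can be carried out without losing the estimates.

\begin{lemma}[Reduction of tame pencils]\label{lem:reduce}
If $L[N]$ is tame, then there are unipotent block upper triangular $g,h$ such that $D^{-1/2}gD^{1/2}$ and $D^{1/2}hD^{-1/2}$ are bounded and $gL[N]h=L[N']$ with $N'$ reduced and small.
\end{lemma}

\begin{proof}
Call a pair $g,h$ with these boundedness properties \emph{moderate}. Such pairs are closed under composition and inversion, and they preserve tameness by \eqref{Eineq}.

First let $n=2$, and apply Proposition~\ref{prp:rescale}(b) with $B_1=B_2=D$. The diagonal scalars of $g$ and $h$ are bounded and mutually inverse, so we may remove them. What remains is a moderate elementary transformation that makes $N$ small. Since $(\kappa_1\kappa_2)^{1/4}\le(\kappa_1/\kappa_2)^{\pm1/4}=(\eta_1/\eta_2)^{\pm1/2}$, the coboundary in Lemma~\ref{lem:arrows}(b) is removed by a second moderate transformation.

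For general $n$ we treat the blocks in order of increasing $q-p$. Let $\wt L$ be the principal submatrix of $L[N]$ on the factors $p,\dots,q$. It is tame, because its inverse is a submatrix of $L[N]^{-1}$. Let $\wt L'$ be obtained from it by setting $N_{pq}=0$. All remaining blocks are small by induction, so $\wt L'$ is tame by Proposition~\ref{prp:rescale}(a). The only nonzero block of $\wt L^{-1}-\wt L'^{-1}$ is $-L_p^{-1}N_{pq}L_q^{-1}$. By \eqref{Eineq}, the pencil $\mtwo{L_p}{N_{pq}}0{L_q}$ is tame. The case $n=2$ provides a moderate elementary transformation that makes $N_{pq}$ reduced and small, and it leaves the blocks already treated unchanged.
\end{proof}

\section{Singularity degree}\label{sec:proofs}

For a path $\gamma$ from $i$ to $j$ let $w_\gamma$ be the sum of the weights $w_e$ of its arrows. By the definitions,
\begin{equation}\label{telescope}
(\eta_i\eta_j)^{1/2}\,t^{w_\gamma}=t^{(1+|\gamma|)/2}.
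\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:degree}]
Write $L=L[N]$.

\step{1: Boundedness} Let $(\mathcal V_i)$ be the smallest family of subspaces $\mathcal V_i\subset\C^{m_i}$ that is invariant under the $\xi_e$ and such that $\bigoplus_i\C^{k_i}\otimes\mathcal V_i$ contains the range of $v$. Let $\mathcal W_i\subset\mathcal V_i$ be the largest invariant family such that $u$ vanishes on $\bigoplus_i\C^{k_i}\otimes\mathcal W_i$. Passing to the spaces $\mathcal V_i/\mathcal W_i$ does not change $r$, and $\mathcal V_i\ne\mathcal W_i$ only if $i$ lies on a connecting path. So a connecting path exists. If $\beta=0$, then only regular factors remain and $r$ is bounded. The converse will follow from Step~2.

\step{2: Lower bound} Put $t=\cE(\eta r)$, which tends to zero with $\eta$. Apply Proposition~\ref{prp:rescale}(b) with $B_1=\eta vv^*$ and $B_2=\eta u^*u$, followed by Proposition~\ref{prp:rescale}(a) and Lemma~\ref{lem:reduce}. We obtain $gLh=L[N']$ with $N'$ reduced and small, and
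\[
\eta\,gvv^*g^*\lesssim D,\qquad\eta\,h^*u^*uh\lesssim D .
\]
By Lemma~\ref{lem:normal}, $g=h^{-1}=\bigoplus_i1\otimes c_i$ and $\xi'_e=c_i\xi_ec_j^{-1}$. For a path $\gamma$ from $i$ to $j$ and a fixed $T$, Lemma~\ref{lem:arrows}(a) and \eqref{telescope} give
\[
\eta\,|u(T\otimes\xi_\gamma)v|=\eta\,|uh(T\otimes\xi'_\gamma)gv|\lesssim t^{(1+|\gamma|)/2}.
\]
Choosing a longest connecting path yields $\eta\lesssim t^{(1+\beta)/2}$.

\step{3: Upper bound} Now define $t$ by $\eta=t^{(1+\beta)/2}$. For $x\in\C^{m_i}$ let $u[x]$ denote the map $y\mapsto u(y\otimes x)$ on $\C^{k_i}$. Given $\epsilon>0$, choose upper triangular matrices $c_j$ such that
\[
|c_jx|^2=\sum_i\ \sum_{\gamma:\,i\to j}t^{-2w_\gamma}\Big(\frac\eta{\eta_i}\,|u[\xi_\gamma x]|^2+\epsilon\,|\xi_\gamma x|^2\Big),\qquad x\in\C^{m_j}.
\]
The sum is finite because $N$ is strictly triangular, and the trivial path makes it positive definite. Appending an arrow $e:i\to j$ to a path shows that $|c_i\xi_ex|\le t^{w_e}|c_jx|$. Hence, with $g=\bigoplus_j1\otimes c_j$, the pencil $gNg^{-1}$ is small and $gLg^{-1}=L[gNg^{-1}]$ is tame.

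The trivial paths give $\eta\,g^{-*}u^*ug^{-1}\lesssim D$. By \eqref{telescope}, every connecting path from $i$ to $j$ satisfies $\eta^2t^{-2w_\gamma}\le\eta_i\eta_j$. So $\eta\,gvv^*g^*\lesssim D$ once $\epsilon=\epsilon(t)$ is small enough. Now \eqref{Eineq} gives $\cE(\eta r)\lesssim t$. This proves the first part of Theorem~\ref{thm:degree}.

\step{4: The density} Let $P$ have size $K$. We may assume $P\ne E$. By \cite{MSY}, the rational functions of $s_1,\dots,s_d$ form a skew field of affiliated operators, and this field is closed under adjoints. Let the columns of $U$ be a basis of the kernel of $P-E$ over this field, and put $Q=U(U^*U)^{-1}U^*$, with $Q=0$ if the kernel is trivial. Then $r=(P-E+Q)^{-1}-Q$ is the Moore--Penrose inverse of $P-E$. It is rational, and
\[
\cE(\eta r)=K\int_{\tau\ne E}\log\Big(1+\frac{\eta^2}{(\tau-E)^2}\Big)\rho(\dd\tau).
\]

The Stieltjes transform of a self-adjoint matrix of polynomials in free semicircular elements is algebraic \cite{SS}. It therefore has a convergent Puiseux expansion at $E$. By Stieltjes inversion, $\rho$ has a density on each side of $E$, given by a Puiseux series. If both series vanish, then $r$ is bounded and $\beta=0$. Otherwise $r$ is unbounded, so $\beta>0$, and there is a $\sigma<1$ for which the limits $c_\pm$ exist, are finite and are not both zero. The integral is then of order $\eta^{1-\sigma}$ if $\sigma>-1$, and it is $O(\eta^2|\log\eta|)$ if $\sigma\le-1$. Comparison with Steps 2 and~3 gives $1-\sigma=2/(1+\beta)$. That is, $\sigma=\ell/(\ell+2)$ with $\ell=\beta-1$. A positive path length is a multiple of $\frac16$ and is at least $\frac13$.

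\step{5: All values occur} The scalar pencil $2+s_1$ is an edge. The pencil $1+(s_1+\ii s_2)/\sqrt2$ is a cusp, since for $B=\eta$ equation \eqref{Dyson} reduces to $V(\eta+V)^2=\eta$. Let $L$ be upper bidiagonal with $a$ edges and $b$ cusps of this form on the diagonal and with semicircular elements above it, all in different variables. No two factors are equivalent or dual, and no superdiagonal entry is a coboundary. So the longest path with $\xi_\gamma\ne0$ passes through all factors and has length $\frac a3+\frac b2$. Every multiple of $\frac16$ that is at least $\frac13$ has this form. For the Hermitization $P$ of $L$ we have $\cE(\eta P^{-1})=2\cE(\eta L^{-1})$, so $\ell=\frac a3+\frac b2-1$ at $E=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:centered}]
All factors are centered, so $Y_p=0$ by \eqref{balanced}, and they are of bulk type. The normal form is centered as well, so $R(N)=0$. By Lemma~\ref{lem:arrows}(c), $\xi_e=0$ for all arrows of positive excess. Hence $\beta$ is the least $k$ such that all products of $k$ matrices $\xi_e$ vanish.

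The ranges of these products, for $k=0,\dots,\beta$, form a flag on whose $\beta$ successive quotients all $\xi_e$ vanish. So the Loewy length is at most $\beta$. Conversely, take a triangular form with $\ell+1$ diagonal blocks that are direct sums of representatives. The reduction to normal form leaves these blocks unchanged, so all products of $\ell+1$ matrices $\xi_e$ vanish. By Lemma~\ref{lem:normal} this holds in every normal form. Thus $\beta=\ell+1$. Finally, $c_+=c_-$ because $H$ and $-H$ have the same distribution.
\end{proof}

\appendix

\section{Examples}\label{sec:examples}

\emph{Variance profiles.} For a profile $S=(s_{lk})$ with support, the coefficients of the associated pencil span the matrices that vanish wherever $S$ does. A subspace $U$ with $\dim(A_1U+\dots+A_dU)=\dim U$ is then a coordinate subspace. So the factors are the fully indecomposable blocks in the normal form of \cite{KR}, and the Loewy length is one more than the length of the longest increasing sequence defined there. Corollary~\ref{cor:centered} thus contains \cite[Theorem~2.8]{KR}. Profiles without support, whose density of states has an atom at the origin, are covered by Theorems~\ref{thm:main} and~\ref{thm:degree}.

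\medskip\noindent\emph{The distinguished arrows.} The pencil $\mtwo L10L$ is governed by $L^{-2}$. For $L=s_1$ its off-diagonal entry is an arrow of excess $1$. So $\beta=3$ and $\sigma=\frac12$, as for $s_1^2$. For $L=2+s_1$ we get $\beta=\frac13+\frac13+1$ and $\sigma=\frac14$, as for $(2+s_1)^2$. For $L=1+(s_1+\ii s_2)/\sqrt2$ the entry has a component along the loop of excess $\frac12$, so $\beta=\frac32$ and $\sigma=\frac15$.

\medskip\noindent\emph{Vanishing exponents.} The Hermitization of $\mtwo{2+s_1}{s_3}0{2+s_2}$ has $\beta=\frac23$, so its density vanishes like $|\tau|^{1/5}$. Replacing one of the two edges by a cusp gives $|\tau|^{1/11}$.

\section{Positive maps and contractions}

\begin{lemma}\label{lem:pos}
Let $(H_\alpha)$ and $(H'_\alpha)$ be tuples of Hermitian matrices with associated maps $\cS$ and $\cS'$, and let $\cT Z=\sum_\alpha H_\alpha ZH'_\alpha$.
\begin{enumerate}
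\item[(i)] If $\cS V\le\lambda V$ for some $V>0$, then $\|\cS\|\le\lambda$. Moreover $\|\cT\|^2\le\|\cS\|\|\cS'\|$.
\item[(ii)] Suppose $\cS f=f>0$ and $\cS'f'=f'>0$, and let $\mathfrak C_\pm=\{c:H_\alpha c=\pm cH'_\alpha\text{ for all }\alpha\ge1\}$. Then $\ker(1\mp\cT)=f\mathfrak C_\pm=\mathfrak C_\pm f'$. If $|\cT Z|=|Z|$, then $Z=fc$ and $\cT Z=fc'$ with $H_\alpha c=c'H'_\alpha$ and $H_\alpha c'=cH'_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $\cS$ is self-adjoint and preserves positivity, so $\|\cS\|=\lim_k|\cS^kV|^{1/k}$ for every $V>0$. This gives the first claim. With $V=1$ it also shows that the map associated with $(H_\alpha\oplus H'_\alpha)$ has norm $\max(\|\cS\|,\|\cS'\|)$. As $\cT$ is a restriction of that map, rescaling the two tuples gives the second claim.

(ii) Expanding the square gives
\[
\sum_\alpha\big|f^{1/2}(H_\alpha c\mp cH'_\alpha)f'^{1/2}\big|^2=2\re\tr\big(f'c^*(1\mp\cT)(fc)\big).
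\]
So $\ker(1\mp\cT)\subset f\mathfrak C_\pm$. The converse is immediate, and the other description is symmetric. For the last claim, decompose $Z$ into eigenvectors of the self-adjoint contraction $\cT$.
\end{proof}

We apply (ii) to non-Hermitian tuples through their Hermitizations, with $Z$ supported in one of the four corners. For example, if $|\sum_\alpha A_\alpha WA'_\alpha|=|W|$, then $W=fc$ and $\sum_\alpha A_\alpha WA'_\alpha=fc'$ with $A_\alpha c=c'A_\alpha'^*$.

\begin{lemma}\label{lem:tri}
If $T=\mtwo ab0c$ is a contraction, then $|\ip y{bx}|^2\le(|y|^2-|a^*y|^2)(|x|^2-|cx|^2)$.
\end{lemma}

\begin{proof}
Apply $2\re\ip{y'}{Tx'}\le|x'|^2+|y'|^2$ to $x'=(a^*y,x)$ and $y'=(y,cx)$. Then optimize over complex multiples of $x$.
\end{proof}

\end{document}
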